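\documentclass[prb,aps,preprint,amsmath,amssymb]{revtex4-1}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\Av}[1]{\Big\langle\!\!\Big\langle #1\Big\rangle\!\!\Big\rangle}

\begin{document}

\title{The Binding Threshold of Many Weakly Coupled Polarons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ Fr\"ohlich polarons with coupling constant $\alpha$ and Coulomb repulsion $U$, without imposing particle statistics. It is shown that the least $U\ge2\alpha$ at which they do not bind equals $2\alpha+\alpha^3\kappa_c(\alpha^{5/2}N)+o(\alpha^3)$ as $\alpha\to0$, uniformly in $N$. The function $\kappa_c$ is given by an explicit variational problem in three dimensions. In particular, the critical repulsion above which no number of polarons binds is $2\alpha+\kappa_*\alpha^3+o(\alpha^3)$ with $0<\kappa_*<\infty$. Below it we find, to leading order, the binding energy per particle in the thermodynamic limit. The size of the smallest bound clusters is of order $\alpha^{-5/2}$.
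\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Frank, Lieb, Seiringer and Thomas\cite{flst} proved that $N$ Fr\"ohlich polarons with coupling constant $\alpha$ do not bind, whatever $N$, once their Coulomb repulsion $U$ exceeds a finite critical value $U_c(\alpha)$. The field induces an attraction $-2\alpha/r$, so the physical range is $U>2\alpha$; below it the system collapses.\cite{gm} At strong coupling binding is studied through the Pekar--Tomasevich functional.\cite{ms,lewin} At weak coupling the bound on $U_c(\alpha)$ in Ref.~\onlinecite{flst} is not linear in $\alpha$, except for $N=2$, where it reads $53.2\,\alpha$. The behavior of $U_c(\alpha)$ for small $\alpha$ is posed as an open problem in Refs.~\onlinecite{flst,review}. So is the nature of the bound phase $2\alpha<U<U_c(\alpha)$, which might be, for instance, a gas of bipolarons.

In this paper we locate the threshold at weak coupling, for every $N$ and with the exact constant. In particular,
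\begin{equation}\label{intro}
U_c(\alpha)=2\alpha+\kappa_*\alpha^3+o(\alpha^3).
\end{equation}
We also compute the energy of the bound phase. The difficulty is that absence of binding is an exact inequality, $E^{(N)}\ge NE^{(1)}$, while $E^{(1)}$ is not known exactly. No error proportional to $N$ is allowed, however small its coefficient.

The way around this comes from Gridnev's work on bound states at threshold.\cite{gridnev} There one subtracts the net Coulomb repulsion from the interaction of the decay products. The remainder falls off faster, and the operator $-\Delta+A/r$ controls it uniformly down to zero energy, for any $A>0$. (The same mechanism appears in Refs.~\onlinecite{hos,fls}. The second of these bounds the radius of a multipolaron at threshold, but does not locate the threshold.) We subtract the net repulsion $(U-2\alpha)/r$ in the path integral, and replace the Green's function bound of Ref.~\onlinecite{gridnev} by a form inequality that holds for any number of repelling centers. Together with the kinetic energy, the net repulsion then controls a potential $\mathcal W$ that vanishes for isolated particles, and all errors are charged to $\mathcal W$.

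Several other known ideas are used. We decompose the Coulomb kernel by scales as in Ref.~\onlinecite{fdl}. The Clark--Ocone formula was applied to polarons by Bley and Thomas.\cite{bt} Lemma~\ref{lem:unif} is a version of the block estimates of Ref.~\onlinecite{gpv}. The limiting functional is of the type found for the charged Bose gas,\cite{dyson,ls} and our trial states adapt those of Solovej.\cite{solovej} The link between that gas and bosonic polarons at $U=2\alpha$ is due to Benguria, Frank and Lieb,\cite{bfl} who obtained an $N^{7/5}$ law in the Pekar--Tomasevich approximation.

The plan is as follows. Sec.~\ref{sec:2} introduces the model and the functional and states the main theorem. In Sec.~\ref{sec:3} we pass to a path measure and bound the retarded attraction. Sec.~\ref{sec:4} contains the proof of Theorem~\ref{th:main}. In Sec.~\ref{sec:5} we deduce the stability diagram (Theorem~\ref{th:diag}) and the energy per particle (Theorem~\ref{th:thermo}). Appendix~\ref{sec:6} collects the estimates for a single polaron.

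Physically, at $U=2\alpha$ the mean field cancels, and what binds is the zero--point energy of the coupled density and phonon modes. The situation resembles that of self--bound droplets in Bose mixtures.\cite{petrov} The relevant clusters have about $\alpha^{-5/2}$ particles and radius about $\alpha^{-1/2}$. Their Coulomb energy competes with the gain when $U-2\alpha\sim\alpha^3$.

\section{Formulation of the Main Theorem}\label{sec:2}

Let $\mathcal F$ be the bosonic Fock space over $L^2(\R^3)$, with vacuum $\Omega$ and number operator $H_f$. On $L^2(\R^{3N})\otimes\mathcal F$ we consider, in the form sense,
\begin{gather}
H^{(N)}_U=\sum_{i=1}^N\bigl[-\Delta_i-\sqrt\alpha\,\varphi(x_i)\bigr]+H_f+UV_C(X),\qquad V_C(X)=\sum_{i<j}\frac1{|x_i-x_j|},\\
\varphi(x)=\frac1{\sqrt2\,\pi}\int\frac{dk}{|k|}\bigl(e^{ikx}a(k)+e^{-ikx}a^*(k)\bigr).
\end{gather}
Let $E^{(N)}_U$ be the bottom of the spectrum and put $\mathsf E_N:=E^{(N)}_U-NE^{(1)}$. It is known\cite{llp,ly} that $-\alpha-\alpha^2/3\le E^{(1)}\le-\alpha$, and that the energy is subadditive in $N$.\cite{gm,flst} Hence $\mathsf E_N$ is non--positive and non--increasing in $N$. The polarons \emph{bind} if $\mathsf E_N<0$.

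Throughout, $C$ and $c$ are positive constants independent of $\alpha$, $N$ and of the parameters $\varepsilon$, $T$ introduced below. For $\sigma\ge0$ we define
\begin{equation}\label{e}
e(\sigma):=\frac12\int\frac{dk}{(2\pi)^3}\Bigl[\sqrt{(1+k^2)^2+16\pi\sigma}-(1+k^2)-\frac{8\pi\sigma}{1+k^2}\Bigr].
\end{equation}
The bracket equals $-\bigl[\sqrt{(1+k^2)^2+16\pi\sigma}-1-k^2\bigr]^2/[2(1+k^2)]$. Thus $e$ is concave, negative for $\sigma>0$, and
\begin{equation}\label{ebound}
|e(\sigma)|\le C\min\{\sigma^2,\sigma^{5/4}\},\qquad|e'(\sigma)|\le C\sigma .
\end{equation}
For real $u\in H^1(\R^3)$ let
\[
\mathsf T[u]=\int|\nabla u|^2,\qquad\mathsf P[u]=-\int e(u^2),\qquad\mathsf D[u]=\frac12\iint\frac{u(x)^2u(y)^2}{|x-y|}\,dx\,dy ,
\]
and for $\kappa,m>0$ let
\begin{equation}\label{func}
\mathcal E_\kappa(m):=\inf_{\int u^2\le m}\bigl(\mathsf T-\mathsf P+\kappa\mathsf D\bigr)[u],\qquad\kappa_c(m):=\sup_{0<\int u^2\le m}\frac{(\mathsf P[u]-\mathsf T[u])_+}{\mathsf D[u]} .
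\end{equation}
Then $\mathcal E_\kappa(m)\le0$, with strict inequality exactly when $\kappa<\kappa_c(m)$. We put $\kappa_*:=\sup_m\kappa_c(m)$.

The next lemma is our substitute for the Green's function bound of Ref.~\onlinecite{gridnev}. For $\sigma=u^2$ it is an inequality of Lions.\cite{lions}

\begin{lemma}\label{lem:coul}
Let $0\le\sigma\in L^1\cap L^\infty(\R^3)$ be non--zero and $W=\sigma*|x|^{-1}$. Then for all $u\in H^1(\R^3)$
\begin{equation}
\int\sqrt\sigma\,|u|^2\le(4\pi)^{-1/2}\|\nabla u\|\,\|W^{1/2}u\| .
\end{equation}
\end{lemma}

\begin{proof}
For $u\in C_0^\infty$, integration by parts gives
\[
0\le\int|\nabla u-u\nabla W/W|^2=\int|\nabla u|^2-4\pi\int|u|^2\sigma/W .
\]
Now write $\sqrt\sigma=(\sigma/W)^{1/2}W^{1/2}$ and use the Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:func}
The function $\kappa_c$ is continuous and non--decreasing, it vanishes for small $m$, and $0<\kappa_*<\infty$. For $\kappa>0$ and $1\le\lambda\le2$,
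\begin{equation}\label{cont}
\mathcal E_\kappa(m)\ge-C_\kappa m,\qquad\mathcal E_{\kappa/\lambda^3}(\lambda^{5/2}m)\ge\mathcal E_\kappa(m)-C_\kappa(\lambda-1)m .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{ebound}) and Lemma~\ref{lem:coul}, $\mathsf P\le C\int|u|^3\le C\sqrt{\mathsf T\mathsf D}$. So $\kappa_*<\infty$, and $\mathsf P>\mathsf T$ implies $\mathsf T\le C\mathsf D$. Also $\mathsf P\le C\int|u|^{10/3}\le Cm^{2/3}\mathsf T$, so $\kappa_c(m)=0$ for small $m$. The dilation $u\mapsto u(\cdot/t)$ multiplies $\int u^2,\mathsf T,\mathsf P,\mathsf D$ by $t^3,t,t^3,t^5$. Large $t$ shows that $\kappa_*>0$. For $t\in[\frac12,1]$ we get $\kappa_c(t^3m)\ge\kappa_c(m)-C(1-t)$, which gives continuity.

Since $|e(\sigma)|\le\delta\sigma^{3/2}+C_\delta\sigma$ for every $\delta>0$, we have $\mathsf P\le\frac12(\mathsf T+\kappa\mathsf D/8)+C_\kappa\int u^2$. This proves the first inequality in (\ref{cont}). It also shows that $\mathsf T,\mathsf P,\mathsf D\le C_\kappa m$ for every trial function of non--positive energy in the problem $\mathcal E_{\kappa/\lambda^3}(\lambda^{5/2}m)$. Dilating such a function with $t^3=\lambda^{-5/2}$ proves the second inequality.
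\end{proof}

\begin{theorem}\label{th:main}
Fix $\kappa>0$. Let $U=2\alpha+\kappa\alpha^3$ and $m=\alpha^{5/2}N$.

(a) For every $\lambda>1$ there is $\alpha_0>0$ such that for all $\alpha<\alpha_0$ and all $N$
\begin{equation}\label{main}
\mathsf E_N\ge\alpha^{-3/2}\,\mathcal E_{\kappa/\lambda^3}(\lambda^{5/2}m).
\end{equation}

(b) If $\alpha\to0$ and $\liminf m\ge m_0>0$, then $\limsup\alpha^{3/2}\mathsf E_N\le\mathcal E_\kappa(m_0)$.
\end{theorem}

There is no additive error in (\ref{main}), so binding is excluded whenever its right side vanishes. The proof is given in Sec.~\ref{sec:4}.

\section{Upper Bound on the Retarded Attraction}\label{sec:3}

Here and in Sec.~\ref{sec:4.1}, $\alpha$ is small, $N\ge2$ and $U=2\alpha+\kappa\alpha^3$. We insert into $\varphi$ the factor $e^{-\varepsilon^2k^2}$ with $0<\varepsilon\le\alpha$, and mark the resulting objects by a subscript $\varepsilon$. By Lemma~\ref{lem:one}(a) it is enough to prove (\ref{main}) for them, with $\alpha_0$ independent of $\varepsilon$.

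Let $\mathsf p_\tau$ be the kernel of $e^{\tau\Delta}$ in $\R^3$. A \emph{mode} is a pair $(r,z)$ with $r>\varepsilon$ and $z\in\R^3$. We put $g(x)=e^{-|x-z|^2/4r^2}$ and $d\mu=(4\pi^2r^5)^{-1}dr\,dz$. Then
\[
v_\varepsilon(x-y):=\int g(x)g(y)\,d\mu=(\mathsf p_{2\varepsilon^2}*|\cdot|^{-1})(x-y)\le|x-y|^{-1}.
\]
For two configurations $X,Y\in\R^{3N}$ let $g_i=g(x_i)$, $g_i'=g(y_i)$, $\nu_i=g_i-g_i'$, $\nu=\sum_i\nu_i$, and
\begin{equation}
\mathcal D(X,Y):=\int\Bigl(\nu^2-\sum_i\nu_i^2\Bigr)d\mu .
\end{equation}
This is the Coulomb interaction between the dipoles $\delta_{x_i}-\delta_{y_i}$. We shall also need
\begin{gather}
n_X=\sum_ig_i,\qquad S_X=\sum_ig_i\bigl[\alpha(n_X-g_i)\bigr]^{1/2},\\
\mathcal W(X)=\alpha\int(r^{1/4}+r^{-1/4})\,\beta\,S_X\,d\mu,\qquad\beta=\frac1{1+r}.\label{W}
\end{gather}

Let $f(X)=e^{-|X|^2}$, and let $\mathbb W$ be the law of Brownian motion $X_t$, $0\le t\le T$, with generator $\Delta$ and initial density $f/\|f\|_1$. The Feynman--Kac formula\cite{lhb,flst} states that $(f\otimes\Omega,e^{-TH^{(N)}_{U,\varepsilon}}f\otimes\Omega)=\|f\|_1\int f(X_T)e^{\mathcal A_0}d\mathbb W$, where
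\begin{gather*}
\mathcal A_0=\sum_iA(x_i)+\alpha\iint_{s<t}e^{s-t}\sum_{i\ne j}v_\varepsilon\bigl(x_i(t)-x_j(s)\bigr)\,ds\,dt-U\int_0^TV_C(X_t)\,dt,\\
A(x)=\alpha\iint_{s<t}e^{s-t}v_\varepsilon\bigl(x(t)-x(s)\bigr)\,ds\,dt .
\end{gather*}
In the Schr\"odinger representation of $\mathcal F$ the semigroup preserves positivity and $f\otimes\Omega$ is strictly positive. Therefore the exponential rate of this matrix element is $-E^{(N)}_{U,\varepsilon}$.

We now split off the net repulsion. Since
\[
\sum_{i\ne j}v_\varepsilon(x_i-y_j)\le V_C(X)+V_C(Y)-\tfrac12\mathcal D(X,Y),
\]
we have $\mathcal A_0\le\mathcal A$, where
\begin{equation}
\mathcal A:=\sum_iA(x_i)-\frac\alpha2\iint_{s<t}e^{s-t}\mathcal D(X_t,X_s)\,ds\,dt-\kappa\alpha^3\int_0^TV_C(X_t)\,dt .
\end{equation}
Let $dQ=Z^{-1}f(X_T)e^{\mathcal A}d\mathbb W$ be a probability measure, with expectation $\E$. It is invariant under $t\mapsto T-t$. With $\mathcal T:=-\ln Z-NE^{(1)}_\varepsilon T$ we get
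\begin{equation}\label{red}
E^{(N)}_{U,\varepsilon}-NE^{(1)}_\varepsilon\ge\liminf_{T\to\infty}\mathcal T/T .
\end{equation}

The density of $Q$ is bounded. By F\"ollmer's theorem\cite{follmer} there is an adapted drift $b=(b_1,\dots,b_N)$ such that $X_t-\int_0^tb$ is a Brownian motion under $Q$, and the relative entropy obeys $\mathrm{Ent}(Q|\mathbb W)\ge\frac14\E\int|b|^2dt$. Let $\bar b_i$ be the drift of a single polaron from Lemma~\ref{lem:one}(c), evaluated on the path $x_i$. It satisfies $|\bar b_i|\le4\alpha$. We define
\begin{gather}
\mathcal H=\frac14\E\int_0^T|b-\bar b|^2dt,\qquad\mathcal C=\kappa\alpha^3\,\E\int_0^TV_C\,dt,\qquad\K=\mathcal H+\E\int_0^T\mathcal W\,dt+\sqrt T,\\
\av F=\E\iint_{0<s<t<T}e^{s-t}F\,ds\,dt .
\end{gather}
Inside $\av\cdot$ it is understood that $X=X_t$, $Y=X_s$ and $b=b(t)$.

\begin{lemma}\label{lem:ent}
One has $\mathcal T=\mathcal S+\mathcal C+\frac\alpha2\av{\mathcal D}$, where $\mathcal S\ge\mathcal H$ and $\K\le C_\kappa(\mathcal S+\mathcal C)+\sqrt T$.
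\end{lemma}

\begin{proof}
The identity holds with
\[
\mathcal S=\mathrm{Ent}(Q|\mathbb W)-\E\Bigl[\sum_iA(x_i)+\ln f(X_T)\Bigr]-NE^{(1)}_\varepsilon T .
\]
By Lemma~\ref{lem:one}(c), $\E\sum_iA(x_i)\le-NE^{(1)}_\varepsilon T+\E\int(\frac12\bar b\cdot b-\frac14|\bar b|^2)dt$. As $f\le1$, this gives $\mathcal S\ge\mathcal H$.

Put $\sigma_{i,r}=\sum_{j\ne i}\mathsf p_{2r^2}(\cdot-x_j)$. The Schwarz inequality in $z$ gives $\mathcal W\le\sum_iV_i(x_i)$, where
\[
V_i=C\alpha^{3/2}\int_0^\infty(r^{1/4}+r^{-1/4})\,\beta\,r^{-1/2}\sqrt{\sigma_{i,r}}\,dr .
\]
The weight in this integral is integrable. By Newton's theorem the Coulomb potential of $\sigma_{i,r}$ is at most $\sum_{j\ne i}|x-x_j|^{-1}$. Hence Lemma~\ref{lem:coul} yields
\[
c_\kappa V_i\le-\tfrac12\Delta+\tfrac12\kappa\alpha^3\sum_{j\ne i}|x-x_j|^{-1},
\]
with $c_\kappa$ independent of the number and positions of the $x_j$.

Now give each particle its own copy of the field, and let $H_i$ be the corresponding one--polaron Hamiltonians. Lemma~\ref{lem:one}(b), applied in each $x_i$ with the other positions fixed, shows that $\sum_iH_i+\kappa\alpha^3V_C-c_\kappa\mathcal W\ge NE^{(1)}_\varepsilon$. By the Feynman--Kac formula and $\|f\|_2^2\le\|f\|_1$,
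\[
\ln\int f(X_T)\exp\Bigl(\sum_iA(x_i)+\int_0^T(c_\kappa\mathcal W-\kappa\alpha^3V_C)dt\Bigr)d\mathbb W\le-NE^{(1)}_\varepsilon T .
\]
The Gibbs inequality $\E F-\mathrm{Ent}(Q|\mathbb W)\le\ln\int e^Fd\mathbb W$ now gives $c_\kappa\E\int\mathcal W\,dt\le\mathcal S+\mathcal C$.
\end{proof}

If $\av{\mathcal D}>0$, then $\mathcal T\ge0$ and there is nothing to prove. So we assume $\av{\mathcal D}\le0$ from now on. The symbol $o(\K)$ denotes a quantity which, for every $\delta>0$, is at most $\delta\K$ in modulus once $\alpha$ is small and $T$ is large. The smallness of $\alpha$ must not depend on $N$ or $\varepsilon$, while $T$ may depend on everything. In particular, terms that stay bounded as $T\to\infty$ are $o(\K)$. For example, $\av F=\E\int F\,dt+o(\K)$ if $F$ is bounded and independent of $s$. We write $\mathcal L=\Delta_X+\Delta_Y$.

\begin{lemma}\label{lem:ito}
(a) Let $G(X,Y)=G(Y,X)$ be a $C^2$ function, bounded together with its derivatives, with $G(X,X)=0$. Then $\av{(2-\mathcal L)G}=2\av{b\cdot\nabla_XG}+o(\K)$.

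(b) For a smooth vector field $F(X)$, bounded together with its derivatives, $\E\int_0^T(b\cdot F+\operatorname{div}F)\,dt=0$.
\end{lemma}

\begin{proof}
Apply It\^o's formula to $e^{s-t}G(X_t,X_s)$ on $t\in[s,T]$ and integrate over $s$. This gives $\av{(1-\Delta_X)G}=\av{b\cdot\nabla_XG}$ up to a term bounded by $\|G\|_\infty$. By time reversal and symmetry, $\av{\Delta_XG}=\av{\Delta_YG}$. The left side in (b) is the mean of the Stratonovich integral $\int F\circ dX$, which changes sign under time reversal.
\end{proof}

For a field $F=(F_1,\dots,F_N)$ put $[F]=\sum_i(|F_i|^2+\alpha|F_i|)$. Since $|\bar b_i|\le4\alpha$, for every $\delta\in(0,1]$ we have
\begin{equation}\label{drift}
|\av{b\cdot F}|\le\delta\mathcal H+4\delta^{-1}\av{[F]} .
\end{equation}

Our test functions are built from a truncated square. Let $\Psi$ be the even function with
\[
\Psi(0)=\Psi'(0)=0,\qquad\Psi''(\nu)=2\min\{1,\alpha(|\nu|-4)_+^2\},
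\]
and let $\Phi(\nu)=\nu^2-\Psi(\nu)$. The derivative $\Phi'$ is concave on $\R_+$. For $\alpha\le1/64$ one checks that
\begin{equation}\label{Phi}
\begin{gathered}
0\le\Phi\le\nu^2,\qquad\nu\Phi'\le2\Phi,\qquad|\Phi'|\le4\min\{|\nu|,\alpha^{-1/2}\},\\
\Psi\ge c\,\nu^2\min\{1,\alpha\nu^2\}\quad\text{for }|\nu|\ge8 .
\end{gathered}
\end{equation}
For each mode we set
\begin{gather*}
\Pi_X=\sum_{i\ne j}g_ig_j,\qquad R_X=\min\{n_X,\alpha\Pi_X\},\qquad\Pi=\sum_{i\ne j}(g_i+g_i')(g_j+g_j'),\\
n=n_X+n_Y,\qquad R=R_X+R_Y,\qquad S=S_X+S_Y,\qquad\Xi=\min\{n,\Pi\},\\
q=\sum_i\bigl(|\nabla g(x_i)|^2+|\nabla g(y_i)|^2\bigr),\qquad h=\min\{1,\alpha\nu^2\}\,\mathbf 1_{|\nu|>4}.
\end{gather*}
Clearly $|\nu|\le n$ and $r^2q\le n$. If $n_X\ge2$, then $n_X-g_i\ge n_X/2$. It follows that
\begin{equation}\label{RS}
\begin{gathered}
R_X\le\min\{\sqrt2,\sqrt{\alpha n_X}\}\,S_X,\\
\min\{n,\alpha n^2\}\le8R\quad\text{and}\quad\sqrt\alpha\,n^{3/2}\le4S\qquad\text{if }n\ge4 .
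\end{gathered}
\end{equation}
A tilde means that $r$ is replaced by $\sqrt2\,r$. Thus $g\le\tilde g$, $r|\nabla g|\le\tilde g$, and $\int\beta\tilde F\,d\mu\le6\int\beta F\,d\mu$ for $F\ge0$. Finally, let
\begin{equation}
\mathfrak e=h\tilde n+\alpha\tilde\Xi,\qquad\mathcal U=\alpha\int\bigl(\Psi(\nu)+\alpha^{3/4}\beta\,\Xi\bigr)d\mu,\qquad c_\chi(r)=\int_\varepsilon^r2\rho\,e^{-2(r^2-\rho^2)}\chi(\rho)\,d\rho .
\end{equation}

\begin{lemma}\label{lem:mode}
(a) Let $0\le\chi\le2$. Then $0\le c_\chi\le6r^2\beta^2$, and for every $z$
\begin{align*}
(2-\mathcal L)\int c_\chi\Phi(\nu)\frac{dr}{r^5}&\le\int\bigl[\chi\Phi(\nu)-c_\chi\Phi''(\nu)q\bigr]\frac{dr}{r^5},\\
(2-\mathcal L)\int c_\chi\sum_i\nu_i^2\frac{dr}{r^5}&=\int\Bigl[\chi\sum_i\nu_i^2-2c_\chi q\Bigr]\frac{dr}{r^5}.
\end{align*}

(b) Let $0\le\omega\le1$ and $0\le\mathsf c\le Cr^2\beta^2\omega$ be functions of the mode. Put $F_i=\alpha\int\mathsf c\,(\Phi'(\nu)-2\nu_i)\nabla g(x_i)\,d\mu$. Then
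\[
\alpha\int\mathsf c\,\Psi''(\nu)q\,d\mu+[F]\le C\alpha\int\beta\omega\mathfrak e\,d\mu .
\]

(c) For every $\delta>0$,
\[
\alpha\int\beta\omega\mathfrak e\,d\mu\le(\delta+6\alpha^{1/4})\,\mathcal U+C_\delta\,\alpha\int\beta\omega\tilde R\,d\mu .
\]
\end{lemma}

\begin{proof}
(a) We have $c_\chi\le\min\{1,2r^2\}\le6r^2\beta^2$. From $\Delta g=(2r)^{-1}\partial_rg-\frac32r^{-2}g$ we get
\[
\mathcal L\Phi(\nu)=\frac{r^5}2\,\partial_r\bigl(r^{-6}\Phi(\nu)\bigr)+\frac3{2r^2}(2\Phi-\nu\Phi')+\Phi''q .
\]
The middle term is non--negative. Drop it, integrate by parts in $r$, and use $c_\chi(\varepsilon)=0$ and $2c_\chi+c_\chi'/2r=\chi$. For $\nu_i^2$ the middle term vanishes.

(b) The first term is handled by $\Psi''\le2h$ and $r^2q\le\tilde n$. Put $t_i=\Phi'(\nu)-2\nu_i$, so that $|F_i|\le C\alpha\int r\beta^2\omega\tilde g_i|t_i|\,d\mu$. Since $r\beta\le1$ and $\int r^2\beta^3\tilde g_i\,d\mu\le C$, the Schwarz inequality gives
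\[
[F]\le C\alpha^2\int\beta\omega\sum_i\tilde g_i\bigl(|t_i|+t_i^2\bigr)d\mu .
\]
If $|\nu|\le4$, then $t_i=2\sum_{j\ne i}\nu_j$ and $|t_i|\le10$, so the sum is at most $C\tilde\Xi$. If $|\nu|>4$, then $\alpha(|t_i|+t_i^2)\le Ch$ by (\ref{Phi}).

(c) It suffices to show that $h\tilde n\le\delta\Psi+C_\delta\tilde R$. We may assume $|\nu|>4$, so that $\tilde n>4$ and (\ref{RS}) applies. If $\alpha\tilde n\ge1$, use $h\le1$. If $\alpha\tilde n<1$ and $|\nu|<8$, use $h\tilde n\le16\alpha\tilde n^2$. In the remaining case use $h\tilde n\le\delta'h^2/\alpha+\alpha\tilde n^2/\delta'$ and $h^2/\alpha\le C\Psi$.
\end{proof}

\begin{lemma}\label{lem:apr}
One has $\av{\mathcal U}\le C\K$.
\end{lemma}

\begin{proof}
Put $\Gamma=\Phi(\nu)-\sum_i\nu_i^2$. We claim that
\begin{equation}\label{extra}
\alpha^{3/4}(\Gamma+\Xi)\le\tfrac14\Psi+CS .
\end{equation}
If $n\le4$, then $\Gamma=\sum_{i\ne j}\nu_i\nu_j$. The mixed products cancel in $\Gamma+\Pi=2\Pi_X+2\Pi_Y$, and this is at most $4\alpha^{-1/2}S$. If $n>4$, then $\Gamma+\Xi\le\nu^2+n$ and $\sqrt\alpha\,n\le CS$. By (\ref{Phi}), either $\alpha^{3/4}\nu^2\le\frac14\Psi$ or $\nu^2\le C\alpha^{-1/4}$. In the second case $\alpha^{3/4}\nu^2\le C\sqrt\alpha\le CS$. This proves (\ref{extra}).

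Take $G=\alpha\int c_\chi\Gamma\,d\mu$ with $\chi=1+\alpha^{3/4}\beta$. By Lemma~\ref{lem:mode}(a,b) and (\ref{extra}),
\[
(2-\mathcal L)G+[\nabla_XG]\le\alpha\mathcal D-\tfrac34\mathcal U+C\mathcal W(X)+C\mathcal W(Y)+C\alpha\int\beta\mathfrak e\,d\mu ,
\]
and $[\nabla_XG]$ itself is bounded by a multiple of the last term. Lemma~\ref{lem:ito}(a), (\ref{drift}) and $\av{\mathcal D}\le0$ give $\frac34\av{\mathcal U}\le C\K+C\av{\alpha\int\beta\mathfrak e\,d\mu}$. Now apply Lemma~\ref{lem:mode}(c) with $\omega=1$ and small $\delta$, and use $\tilde R\le\sqrt2\,\tilde S$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:4}

\subsection{The lower bound}\label{sec:4.1}

Let $\eta(x)=c\,e^{-\sqrt{1+x^2}}$ with $\int\eta=1$, and $\eta_\ell=\ell^{-3}\eta(\cdot/\ell)$. Then
\begin{equation}\label{harn}
|\nabla\eta_\ell|\le\eta_\ell/\ell,\qquad|\nabla^2\eta_\ell|\le C\eta_\ell/\ell^2,\qquad\eta_\ell(x+y)\le e^{|y|/\ell}\eta_\ell(x).
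\end{equation}
The smoothed density $\varrho_{\ell,X}(z):=\alpha\sum_i\eta_\ell(z-x_i)$ obeys the same bounds. We fix a function $0\le\theta_0\le1$ with a smooth square root, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$.

\begin{lemma}\label{lem:fish}
Let $0<\xi\le1$ and $\varsigma>0$, and let $\alpha$ be small depending on $\xi,\varsigma$. Let $\ell\ge\xi$ and $\varrho=\varrho_{\ell,X}$. Then
\begin{equation}\label{32}
\int_{\{\varrho\ge\varsigma\}}\varrho^{3/2}\,dz\le C_\xi\,\mathcal W(X).
\end{equation}
Put $\mathbf j_0=\theta_0(\varrho/\varsigma)\nabla\varrho/2\varrho$, $\mathbf j=\eta_\ell*\mathbf j_0$ and $I=\alpha^{-1}\int\theta_0(\varrho/\varsigma)|\nabla\sqrt\varrho|^2$. Then
\begin{equation}\label{fish}
\E\int_0^T\sum_i\bigl[(b_i-\bar b_i)\cdot\mathbf j(x_i)-|\mathbf j(x_i)|^2\bigr]dt\ge\E\int_0^TI\,dt-C_{\xi,\varsigma}\,\ell^{-1}\K .
\end{equation}
In particular, $\E\int I\,dt\le C_{\xi,\varsigma}\K$.
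\end{lemma}

\begin{proof}
For $\xi/2<r<\xi$ we have $\eta_\ell\le C\eta_\ell*\mathsf p_{r^2}$, so $\varrho\le\eta_\ell*(C_\xi\alpha n_X)$. By Jensen's inequality,
\[
\int(\varrho-\varsigma/2)_+^{3/2}dz\le\int(C_\xi\alpha n_X-\varsigma/2)_+^{3/2}dz .
\]
The last integrand vanishes unless $n_X\ge2$, and then it is at most $C_\xi\alpha S_X$. Averaging over $r$ gives (\ref{32}).

Apply Lemma~\ref{lem:ito}(b) to $F_i=\mathbf j(x_i)$. The derivative in the argument of $\mathbf j$ contributes $-\sum_i(\operatorname{div}\mathbf j)(x_i)=\alpha^{-1}\int\nabla\varrho\cdot\mathbf j_0=2I$. The dependence of $\mathbf j_0$ on $x_i$ obeys $|\nabla_{x_i}\mathbf j_0|\le C\alpha\ell^{-2}\eta_\ell(z-x_i)\varrho^{-1}\mathbf 1_{\varrho\ge\varsigma}$, and contributes at most $C\ell^{-5}|\{\varrho\ge\varsigma\}|$ in total. Further,
\[
\sum_i|\mathbf j(x_i)|^2\le\alpha^{-1}\int\varrho|\mathbf j_0|^2\le I,\qquad\sum_i|\bar b_i||\mathbf j(x_i)|\le2\ell^{-1}\int_{\{\varrho\ge\varsigma\}}\varrho .
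\]
Together with (\ref{32}) this proves (\ref{fish}). The left side of (\ref{fish}) is at most $\mathcal H$.
\end{proof}

By a \emph{weight} we mean a function $\omega\in[0,1]$ of $z,s,t$ and the path, such that $\av{\int\omega\,dz}\le C\K$. Translates of a weight, and $\eta*\omega$, are again weights. By (\ref{32}), and since $\tilde g\le Cr^3\eta_r(\cdot-z)$, every weight satisfies
\begin{equation}\label{wt}
\Av{\int\omega\,\varrho_{\ell,X}\,dz}\le C_\xi\K\quad(\ell\ge\xi),\qquad\Av{\int\omega\,\alpha\tilde n\,dz}\le C_\xi r^3\K\quad(r\ge\xi).
\end{equation}
From now on $\ell=\alpha^{-1/4}$ and $\varrho_X=\varrho_{\ell,X}$. The next lemma says that the particles are evenly spread on scales below $\ell$.

\begin{lemma}\label{lem:unif}
Let $\omega$ be a weight.

(a) If a function $\phi$, which may depend on $s,t$ and the path, satisfies $|\phi|+|\nabla\phi|\le C\eta*\omega$, then $\av{\alpha\sum_i\phi(x_i)-\int\phi\varrho_X}=o(\K)$.

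(b) If $|K|+|\nabla K|\le C\eta$, then $\av{\int\omega\,|\alpha\sum_iK(z-x_i)-\varrho_X(z)\int K|\,dz}=o(\K)$.

The same holds with $Y$ in place of $X$.
\end{lemma}

\begin{proof}
For $\xi\le\frac12$, (\ref{harn}) gives $|\phi-\phi*\eta_\xi|\le C\xi\,\eta*\omega$. Put $\rho=\varrho_{\xi,X}$. By (\ref{wt}), up to an error $C\xi\K$ with $C$ independent of $\xi$, the quantity in (a) equals $\av{\int\phi\,(\rho-\eta_\ell*\rho)}$.

Let $u=(\sqrt\rho-\sqrt{2\varsigma})_+$, and let a subscript $y$ denote translation by $y$. Then $|\sqrt\rho-\sqrt{\rho_y}|\le|u-u_y|+\sqrt{2\varsigma}$. By Lemma~\ref{lem:fish} at the scale $\xi$, $\av{\|u-u_y\|_2^2}\le C_{\xi,\varsigma}\alpha|y|^2\K$. The Schwarz inequality and (\ref{wt}) now give
\[
\Av{\int|\phi|\,|\rho-\rho_y|}\le C_\xi\bigl(C_{\xi,\varsigma}\alpha|y|^2+\varsigma\bigr)^{1/2}\K .
\]
Average this against $\eta_\ell(y)$ and note that $\alpha\ell^2\to0$. Choosing first $\xi$, then $\varsigma$, then $\alpha$ proves (a).

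For (b), apply (a) to $\phi(x)=\int\omega(z)\,\mathrm{sg}(z)K(z-x)\,dz$, where $\mathrm{sg}$ is the sign of the expression under the modulus. Then use $|K*\varrho_X-\varrho_X\int K|\le C\varrho_X/\ell$.
\end{proof}

Let $r_0,\sigma_0\in(0,1)$ be parameters. We put
\begin{gather*}
\sigma=\tfrac12(\varrho_X+\varrho_Y),\qquad\vartheta=\theta_0(\sigma/\sigma_0),\qquad\mathcal O=\{z:\max(\varrho_X,\varrho_Y)\ge\sigma_0\},\\
\zeta(z)=\sqrt\alpha\sum_i\bigl[\mathsf p_{r_0^2}(z-x_i)-\mathsf p_{r_0^2}(z-y_i)\bigr],\qquad d=\int\frac{dk}{(2\pi)^3}\,\frac{4\pi e^{-2r_0^2k^2}}{1+k^2}.
\end{gather*}
By (\ref{32}), $\av{\int_{\mathcal O}\sigma^{3/2}}\le C\K$ with $C$ independent of $\sigma_0$. In particular, $\mathbf 1_{\mathcal O}$ is a weight.

Suppose that a smooth function $\theta(\sigma)$ vanishes for $\sigma\le\sigma_0$ and is constant for large $\sigma$. Then (\ref{harn}) gives
\begin{equation}\label{slow}
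|\nabla_z\theta|+|\mathcal L\theta|\le C\ell^{-1}\mathbf 1_{\mathcal O},\qquad|\nabla_X\theta|_\infty\le C\alpha\mathbf 1_{\mathcal O},\qquad\Bigl[\int P\,\nabla_X\theta\,dz\Bigr]\le C\alpha\int_{\mathcal O}(|P|+P^2)\,dz
\end{equation}
for any function $P(z)$. Here $|\cdot|_\infty$ is the maximum over the particles. For the last bound we used the Schwarz inequality, the estimate $|\nabla_{x_i}\theta|\le C\alpha\eta_\ell(z-x_i)$, and the boundedness of $\sigma$ where $\theta'\ne0$. The same bounds hold for $\nabla_Y$.

We first remove the dilute regions and the short scales.

\begin{lemma}\label{lem:cut}
For every $\delta\in(0,1)$ there are $r_0$ and $\sigma_0\le\delta^2$ such that for small $\alpha$
\begin{equation}\label{cut}
\frac\alpha2\av{\mathcal D}\ge\Av{4\pi\int_0^\infty d\tau\int\vartheta\,(\mathsf p_\tau*\zeta)^2dz-d\int\vartheta\sigma\,dz}-\delta\K .
\end{equation}
\end{lemma}

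\begin{proof}
Let $c_0$ and $c_1$ be the functions $c_\chi$ for $\chi=\mathbf 1_{r<r_0}$ and $\chi=\mathbf 1_{r>r_0}$. Put $\mathsf c=c_0+(1-\vartheta)c_1$. Then $\mathsf c\le Cr^2\beta^2\omega$, with an absolute constant and $\omega=\max\{\min(1,r_0^2/r^2),1-\vartheta\}$. Consider
\[
G=\alpha\int\Bigl[\mathsf c\,\Phi(\nu)-(c_0+c_1)\sum_i\nu_i^2\Bigr]d\mu .
\]

We first check that all terms in which $\vartheta$ is differentiated are negligible. Put $P(z)=\alpha\int c_1\Phi(\nu)r^{-5}dr$. By (\ref{Phi}), $\alpha\Phi\le4\sqrt\alpha|\nu|$ and $\alpha\nu^2\le1+C\alpha\Psi$. So Lemma~\ref{lem:apr} gives $\av{\int_{\mathcal O}(P+P^2)}\le C\K$, and (\ref{slow}) handles the terms $P\mathcal L\vartheta$ and $P\nabla_X\vartheta$. The mixed term in $\mathcal LG$ is at most $C\sqrt\alpha\int_{r>r_0}\mathbf 1_{\mathcal O}r^{-1}\alpha\tilde n\,d\mu$. Its average is $o(\K)$ by (\ref{wt}).

Apart from these terms, Lemma~\ref{lem:mode}(a) gives
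\[
(2-\mathcal L)G\le\alpha\mathcal D-\alpha\int_{r>r_0}\vartheta\,(\nu^2-2c_1q)\,d\mu+\alpha\int\mathsf c\,\Psi''q\,d\mu ,
\]
and $\nabla_XG=F+F'$. Here $F$ is the field of Lemma~\ref{lem:mode}(b), and $F_i'=-2\alpha\int\vartheta c_1\nu_i\nabla g(x_i)\,d\mu$. Since $|F_i'|\le C\alpha$, (\ref{wt}) gives $\av{[F']}\le C\alpha\K$.

We claim that $\av{\alpha\int\beta\omega\mathfrak e\,d\mu}/\K$ is arbitrarily small if $r_0,\sigma_0$, and then $\alpha$, are small. By Lemmas~\ref{lem:mode}(c) and \ref{lem:apr}, and by time reversal, it suffices to show this with $\tilde R_X$ in place of $\mathfrak e$. Fix a large $\Lambda$. By (\ref{W}) and (\ref{RS}), the modes with $r\notin[\Lambda^{-1},\Lambda]$ or with $\alpha\tilde n_X\le\Lambda^{-1}$ contribute at most $C\Lambda^{-1/4}\K$. For the other modes,
\[
\omega\le r_0^2\Lambda^2+\mathbf 1_{\varrho_X\le4\sigma_0},\qquad\Lambda^{-1}<\alpha\tilde n_X\le C_\Lambda\varrho_{1,X}.
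\]
The term $r_0^2\Lambda^2$ contributes at most $Cr_0^2\Lambda^2\K$. The indicator contributes at most $C_\Lambda\av{\int\omega'\varrho_{1,X}\,dz}$, where $\omega'$ is the indicator of $\{\varrho_{1,X}\ge c_\Lambda,\ \varrho_X\le4\sigma_0\}$. By (\ref{32}) this is a weight, with a constant depending only on $\Lambda$. Lemma~\ref{lem:unif}(b) bounds its contribution by $C_\Lambda\sigma_0\K+o(\K)$. This proves the claim.

Lemmas~\ref{lem:ito}(a) and \ref{lem:mode}(b) and (\ref{drift}) now yield, for suitable $r_0,\sigma_0$,
\[
\frac\alpha2\av{\mathcal D}\ge\Av{\frac\alpha2\int_{r>r_0}\vartheta\,(\nu^2-2c_1q)\,d\mu}-\frac\delta2\K .
\]
With $r^2=r_0^2+\tau$, the $\nu^2$ term is the first term in (\ref{cut}). In the $q$ term, the scales $r>r_1$ contribute $O(r_1^{-3})\K$ by (\ref{wt}). To the scales $r\le r_1$ we apply Lemma~\ref{lem:unif}(b). Since $c_1=(1-e^{-2\tau})/2$, Plancherel's theorem gives $\int c_1\|\nabla g\|_2^2(4\pi^2r^5)^{-1}dr=d/2$. Taking $r_1$ large, we obtain (\ref{cut}).
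\end{proof}

The next lemma extracts the zero--point energy and the kinetic energy of the density at the same time.

\begin{lemma}\label{lem:bog}
Let $1<\lambda\le2$, and let $\delta,r_0,\sigma_0$ be as in Lemma~\ref{lem:cut}. Put $u_X=\sqrt\lambda\,(\sqrt{\varrho_X}-\sqrt{2\sigma_0})_+$. Then for small $\alpha$, with an absolute constant $C$,
\begin{equation}\label{bog}
\mathcal H+\frac{\lambda\alpha}2\av{\mathcal D}\ge\E\int_0^T\Bigl(\frac{\mathsf T[u_{X_t}]}{\lambda\alpha}-\mathsf P[u_{X_t}]\Bigr)dt-C\delta\K .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. Choice of kernels.} Put $\gamma=e^{-2r_0^2k^2}$ and
\[
e_+(\sigma)=\frac12\int\frac{dk}{(2\pi)^3}\Bigl[\sqrt{(1+k^2)^2+16\pi\sigma\gamma}-1-k^2\Bigr].
\]
Then $e_+(\sigma)\le d\sigma$. Also $e_+(\sigma)-d\sigma\ge e(\sigma)$, because the integrand in (\ref{e}) decreases in $\sigma$.

For a real even $w\in C_0^\infty(\R^3)$ let $\hat w=\int e^{-ikx}w\,dx$ and $W=w*\mathsf p_{r_0^2}$. Given $\bar\sigma,\tau_1>0$, consider the condition
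\begin{equation}\label{cond}
(1+k^2)\hat w^2+2\bar\sigma k^2\gamma\,\hat w^4\le4\pi\lambda\int_0^{\tau_1}e^{-2\tau k^2}d\tau\qquad\text{for all }k .
\end{equation}
In terms of $y=4\bar\sigma k^2\gamma\hat w^2$ it reads
\[
y^2+2(1+k^2)y\le16\pi\lambda\bar\sigma\gamma\,(1-e^{-2\tau_1k^2}),
\]
while $2\bar\sigma\|\nabla W\|_2^2=\frac12(2\pi)^{-3}\int y\,dk$. The condition allows $|\hat w|$ up to a continuous function that exceeds $c(1+k^2)^{-1}$. We may approximate that function strictly from below by an element of $C_0^\infty$, and then cut off $w$ in space. Hence the supremum of $2\bar\sigma\|\nabla W\|_2^2$ over all admissible $w$ and $\tau_1$ is $e_+(\lambda\bar\sigma)$.

Choose $\sigma_1>\sigma_0$ with $2d\le\delta\sqrt{\sigma_1}$. By compactness of $[\sigma_0,\sigma_1]$ there are one $\tau_1$ and finitely many $w_a$, $\bar\sigma_a$, $\vartheta_a(\sigma)$ with the following properties. Each pair $w_a,\bar\sigma_a$ satisfies (\ref{cond}). Each $\sqrt{\vartheta_a}$ is smooth and supported in $[\sigma_0,\bar\sigma_a]$. We have $\sum_a\vartheta_a\le\vartheta$, with equality for $\sigma\le\sigma_1$. On the support of $\vartheta_a$ we have $2\sigma\|\nabla W_a\|_2^2\ge e_+(\lambda\sigma)-\delta\sigma^{3/2}$. Consequently, for all $\sigma$,
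\begin{equation}\label{gain}
\sum_a2\sigma\vartheta_a\|\nabla W_a\|_2^2-\lambda d\,\sigma\vartheta\ge\vartheta\,e(\lambda\sigma)-\delta\sigma^{3/2}\vartheta .
\end{equation}
In Steps 2--6 the constants may depend on these data.

\emph{Step 2. Truncation.} For $r_0/2<r<r_0$, the function $\zeta$ is the convolution of $\sqrt\alpha(4\pi r^2)^{-3/2}\nu$ with a probability density. Jensen's inequality, (\ref{Phi}) and Lemma~\ref{lem:apr} give a constant $M_0\ge1$ such that $\av{\int\zeta^2\mathbf 1_{|\zeta|>M_0}}\le C\K$. Let $J$ be a large integer. Since
\[
\sum_{j=1}^J2^jM_0|\zeta|\mathbf 1_{|\zeta|>2^jM_0}\le2\zeta^2\mathbf 1_{|\zeta|>M_0},
\]
there is $M=2^jM_0$ with $j\le J$ such that
\begin{equation}\label{pig}
M\av{\|\zeta^\sharp\|_1}\le C\K/J,\qquad\zeta^\sharp:=\zeta\mathbf 1_{|\zeta|>M},\quad\zeta^\flat:=\zeta-\zeta^\sharp .
\end{equation}
We write $\approx$ for equality up to $C\K/J+o(\K)$, with $C$ independent of $J$. Since $M\le2^JM_0$, the terms $o(\K)$ may contain any power of $M$.

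Lemma~\ref{lem:unif}(b) with $K=\mathsf p_{r_0^2}$, together with $\av{\int_{\mathcal O}|\zeta|}\le C\K$, shows that
\begin{equation}\label{time}
\Av{\int_{\mathcal O}|\varrho_X-\varrho_Y|\,dz}=o(\K).
\end{equation}
So in $L^1(dz)$ the argument of $\vartheta_a$ may be taken to be $\sigma$, $\varrho_X$ or $\varrho_Y$. Moreover, by (\ref{slow}), translation by $y$ changes $\vartheta_a$ and $\sqrt{\vartheta_a}$ in $L^1$ by at most $C|y||\mathcal O|/\ell$. So these factors can be moved through convolutions of bounded functions at a cost $o(\K)$.

\emph{Step 3. The test field.} Fix an even $\Phi_1\in C_0^\infty(\R)$ with $\Phi_1(y)=y^2$ for $|y|\le\max_a\|w_a\|_1$. Put $\Phi_M=M^2\Phi_1(\cdot/M)$ and
\begin{gather*}
G=\sum_a\int\vartheta_a\,\Phi_M(w_a*\zeta)\,dz,\qquad\mathbf B_{t,s}=\sum_a\nabla W_a*\bigl(\vartheta_a\,\Phi_M'(w_a*\zeta)\bigr),\\
\mathbf A_t=\int_0^te^{s-t}\,\mathbf B_{t,s}\,ds .
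\end{gather*}
Then $\mathbf A=\nabla\mathcal B$, and $|\mathcal B|+|\mathbf A|+|\nabla\mathbf A|\le CM\eta*\omega$ with the weight $\omega=\int_0^te^{s-t}\mathbf 1_{\mathcal O}\,ds$. Up to a field that is negligible by (\ref{slow}), $\nabla_{x_i}G=\sqrt\alpha\,\mathbf B(x_i)$.

Let $\mathbf j$ and $I$ be as in Lemma~\ref{lem:fish}, with $\ell=\alpha^{-1/4}$ and $\varsigma=\sigma_0$. We insert $F_i=\mathbf j(x_i)-\sqrt\alpha\,\mathbf A(x_i)$ into the inequality $\mathcal H\ge\E\int[(b-\bar b)\cdot F-|F|^2]dt$. The term $\sqrt\alpha\sum_i\bar b_i\cdot\mathbf A(x_i)$ is negligible by (\ref{wt}). By (\ref{fish}) and Lemma~\ref{lem:ito}(a),
\begin{equation}\label{dual}
\mathcal H\ge\E\int_0^T\Bigl[I+2\sqrt\alpha\sum_i(\mathbf j\cdot\mathbf A)(x_i)-\alpha\sum_i|\mathbf A(x_i)|^2\Bigr]dt-\frac12\av{(2-\mathcal L)G}-o(\K).
\end{equation}

\emph{Step 4. The cross term.} Write $\mathbf j=\sqrt\alpha\,(\mathbf j'+\mathbf j'')$, where $\sqrt\alpha\,\mathbf j'$ is the convolution of $\eta_\ell$ with the restriction of $\mathbf j_0$ to $\{|\mathbf j_0|\le\Lambda\sqrt\alpha\}$. Then $\alpha\sum_i|\mathbf j''(x_i)|\le I/\Lambda$, so $\mathbf j''$ contributes at most $CM\K/\Lambda$. Also $|\mathbf j'|\le\Lambda$ and $|\nabla\mathbf j'|\le\Lambda/\ell$. By Lemma~\ref{lem:unif}(a) we may replace $\alpha\sum_i(\mathbf j'\cdot\mathbf A)(x_i)$ by
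\[
\int\varrho_X\,\mathbf j'\cdot\nabla\mathcal B=-\int\mathcal B\operatorname{div}(\varrho_X\mathbf j'),
\]
whose average is $O(M\Lambda/\ell)\K$. Since $\Lambda$ is arbitrary, the cross term in (\ref{dual}) is $o(\K)$.

\emph{Step 5. The term $(2-\mathcal L)G$.} Derivatives of $\vartheta_a$ contribute $o(\K)$, by (\ref{slow}) and (\ref{wt}). Further,
\[
\mathcal L\Phi_M(w_a*\zeta)=\Phi_M'\cdot(\Delta w_a*\zeta)+\Phi_M''\cdot\alpha\sum_i\bigl(|\nabla W_a(z-x_i)|^2+|\nabla W_a(z-y_i)|^2\bigr).
\]
By Lemma~\ref{lem:unif}(b), the factor multiplying $\Phi_M''$ can be replaced by $2\sigma\|\nabla W_a\|_2^2$. Next we replace $\zeta$ by $\zeta^\flat$, first in $\Delta w_a*\zeta$ and then inside $\Phi_M$ and its derivatives. This costs at most $CM\|\zeta^\sharp\|_1$, and afterwards $\Phi_M$ is the exact square. Hence
\begin{equation}\label{lap}
\frac12\av{(2-\mathcal L)G}\approx\sum_a\Av{\int\vartheta_a\Bigl[(w_a*\zeta^\flat)\,(1-\Delta)(w_a*\zeta^\flat)-2\sigma\|\nabla W_a\|_2^2\Bigr]dz}.
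\end{equation}

\emph{Step 6. The quadratic term.} By Lemma~\ref{lem:unif}(a) we may replace $\alpha\sum_i|\mathbf A(x_i)|^2$ by $\int\varrho_X|\mathbf A|^2$. Put
\[
\mathbf Y^a_{t,s}=\nabla W_a*w_a*\zeta^\flat,\qquad\mathbf B^0=2\sum_a\vartheta_a(\varrho_X)\mathbf Y^a .
\]
By Step 2, $\av{\|\mathbf B-\mathbf B^0\|_1}\le C\av{\|\zeta^\sharp\|_1}+o(\K)$. By (\ref{harn}) and the compact support of $\vartheta_a$, we have $\varrho_X(|\mathbf B|+|\mathbf B^0|)\le CM$. So $\mathbf B$ may be replaced by $\mathbf B^0$. By convexity, the quadratic term is then at most
\begin{equation}\label{three}
4\sum_a\bar\sigma_a\,\E\int_0^Tdt\int_0^tds\int_0^tds'\,e^{s+s'-2t}\int\vartheta_a(\varrho_{X_t})\,\mathbf Y^a_{t,s}\cdot\mathbf Y^a_{t,s'}\,dz .
\end{equation}
The untruncated field is additive: $\zeta(X_t,X_{s'})-\zeta(X_t,X_s)=\zeta(X_s,X_{s'})$. Therefore
\[
2\,\mathbf Y^a_{t,s}\cdot\mathbf Y^a_{t,s'}=|\mathbf Y^a_{t,s}|^2+|\mathbf Y^a_{t,s'}|^2-|\mathbf Y^a_{s,s'}|^2 ,
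\]
up to an $L^1$ error bounded by $CM$ times the sum of the three norms $\|\zeta^\sharp\|_1$.

Under the time measure in (\ref{three}), the pair $(t,s)$ has density $e^{s-t}(1-e^{-t})$, and so does $(t,s')$. The pair $(s_1,s_2)=(\max\{s,s'\},\min\{s,s'\})$ has density $e^{s_2-s_1}(1-e^{-2(T-s_1)})$. These densities are bounded by the one in $\av\cdot$, and differ from it by a bounded total mass. By (\ref{pig}) and (\ref{time}), the expression (\ref{three}) is thus
\begin{equation}\label{quad}
\approx2\sum_a\bar\sigma_a\Av{\int\vartheta_a\,|\nabla W_a*w_a*\zeta^\flat|^2dz}.
\end{equation}

\emph{Step 7. Conclusion.} Add (\ref{dual}) to $\lambda$ times (\ref{cut}). In the positive term keep only $\tau\le\tau_1$, and use $\vartheta\ge\sum_a\vartheta_a$ and
\[
(\mathsf p_\tau*\zeta)^2\ge(\mathsf p_\tau*\zeta^\flat)^2-2M|\mathsf p_\tau*\zeta^\sharp| .
\]
In this term and in (\ref{lap}) and (\ref{quad}), move $\sqrt{\vartheta_a}$ onto $\zeta^\flat$. For each $a$ the terms quadratic in $\zeta^\flat$ then form a Fourier multiplier evaluated on $\sqrt{\vartheta_a}\,\zeta^\flat$. This multiplier is the difference of the two sides of (\ref{cond}), so it is non--negative. Taking $J$ large and then $\alpha$ small, and using (\ref{gain}), we obtain
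\[
\mathcal H+\frac{\lambda\alpha}2\av{\mathcal D}\ge\E\int_0^TI\,dt+\Av{\int\vartheta\,e(\lambda\sigma)\,dz}-C\delta\K
\]
with an absolute constant $C$. Finally, $I\ge\mathsf T[u_X]/\lambda\alpha$. By the concavity of $e$ and (\ref{ebound}),
\[
\vartheta\,e(\lambda\sigma)\ge\tfrac12\bigl[e(u_X^2)+e(u_Y^2)\bigr]-C\sqrt{\sigma_0}\,\sigma^{3/2}\mathbf 1_{\mathcal O}.
\]
Since $\sqrt{\sigma_0}\le\delta$, this proves (\ref{bog}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(a)]
We may assume $\lambda\le2$ and $N\ge2$. Put $\alpha'=\lambda\alpha$. We have $u_X^2\le\lambda\varrho_X\mathbf 1_{\varrho_X\ge\sigma_0}$. Applying Newton's theorem to the terms with $i\ne j$, we get
\[
\mathsf D[u_X]\le\lambda^2\alpha^2V_C(X)+C\alpha\int_{\{\varrho_X\ge\sigma_0\}}\varrho_X .
\]
Hence $\mathcal C\ge\kappa\lambda^{-3}\alpha'\,\E\int\mathsf D[u_{X_t}]\,dt-o(\K)$.

Write $u_X(z)=u(\sqrt{\alpha'}z)$. Then $\int u^2\le\alpha'^{5/2}N=\lambda^{5/2}m$, and
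\[
\frac{\mathsf T[u_X]}{\alpha'}-\mathsf P[u_X]+\frac{\kappa\alpha'}{\lambda^3}\mathsf D[u_X]=\alpha'^{-3/2}\Bigl(\mathsf T-\mathsf P+\frac\kappa{\lambda^3}\mathsf D\Bigr)[u]\ge\alpha^{-3/2}\mathcal E_{\kappa/\lambda^3}(\lambda^{5/2}m).
\]
Here we used $\mathcal E\le0$. By Lemmas~\ref{lem:ent} and \ref{lem:bog},
\begin{align*}
\mathcal T&\ge\lambda^{-1}\Bigl(\mathcal H+\frac{\lambda\alpha}2\av{\mathcal D}+\mathcal C\Bigr)+(1-\lambda^{-1})(\mathcal S+\mathcal C)\\
&\ge T\alpha^{-3/2}\mathcal E_{\kappa/\lambda^3}(\lambda^{5/2}m)-C\delta\K+(1-\lambda^{-1})(\mathcal S+\mathcal C).
\end{align*}
Choose $\delta$ small in terms of $\kappa$ and $\lambda$. By Lemma~\ref{lem:ent} the last two terms together are then at least $-\sqrt T$. Now (\ref{main}) follows from (\ref{red}) on letting $\varepsilon\to0$.
\end{proof}

\subsection{The upper bound}\label{sec:4.2}

\begin{proof}[Proof of Theorem~\ref{th:main}(b)]
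By density it suffices to bound the limit by $(\mathsf T-\mathsf P+\kappa\mathsf D)[u]$, where $0\le u\in C_0^\infty$ and $\int u^2<m_0$. We treat the particles as bosons with field $\psi(x)$ and number operator $\hat N$, and let $H$ be the direct sum of the $H_U^{(j)}$. In position space $\varphi=v^{1/2}(a+a^*)$, where $v=4\pi(-\Delta)^{-1}$.

For $\sigma\ge0$ and $\hat v=4\pi/k^2$ define the positive matrices
\[
D=\begin{pmatrix}k^2&0\\0&1\end{pmatrix},\qquad V=\begin{pmatrix}k^2+4\sigma\hat v&-2\sqrt{\sigma\hat v}\\-2\sqrt{\sigma\hat v}&1\end{pmatrix},\qquad\Sigma=D^{1/2}(D^{1/2}VD^{1/2})^{-1/2}D^{1/2},
\]
and put $s_\pm=\frac12(\Sigma^{\pm1}-1)$. Note that $s_\pm=0$ for $\sigma=0$. A positive $2\times2$ matrix satisfies $(\operatorname{tr}B^{1/2})^2=\operatorname{tr}B+2\sqrt{\det B}$. Hence
\begin{equation}\label{symb}
\frac12\operatorname{tr}(Ds_-+Vs_+)=\frac12\Bigl[\sqrt{(1+k^2)^2+16\pi\sigma}-1-k^2\Bigr]-\frac{4\pi\sigma}{k^2}.
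\end{equation}
The integral of this over $dk/(2\pi)^3$ converges absolutely and equals $e(\sigma)-\sigma$.

Take a real normalized $\phi\in C_0^\infty$, and let $\phi_{z,k}(x)=L^{-3/2}\phi((x-z)/L)e^{ikx}$. With $\sigma=u(\sqrt\alpha z)^2$ define, on $L^2\oplus L^2$,
\[
\Gamma_\pm=\int_{\Lambda^{-1}\le|k|\le\Lambda}\frac{dz\,dk}{(2\pi)^3}\,s_\pm\otimes|\phi_{z,k}\rangle\langle\phi_{z,k}| .
\]
These operators are real, symmetric and of trace class. The inequality $\left(\begin{smallmatrix}\Sigma&1\\1&\Sigma^{-1}\end{smallmatrix}\right)\ge0$ implies $\left(\begin{smallmatrix}1+2\Gamma_+&1\\1&1+2\Gamma_-\end{smallmatrix}\right)\ge0$. For $\gamma=\frac12(\Gamma_++\Gamma_-)$ and $\xi=\frac12(\Gamma_+-\Gamma_-)$ this means $\left(\begin{smallmatrix}\gamma&\xi\\\xi&1+\gamma\end{smallmatrix}\right)\ge0$. Under this condition there is a quasi--free state of the fields $(\psi,a)$ with density matrix $\gamma$ and pairing matrix $\xi$.\cite{nam,solovej} We shift it so that
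\[
\langle\psi(x)\rangle=\psi_0(x):=\alpha^{-1/2}u(\sqrt\alpha x),\qquad\langle a\rangle=\sqrt\alpha\,v^{1/2}\rho,\qquad\rho(x):=\psi_0(x)^2+\gamma_{11}(x,x).
\]
By Wick's rule,
\begin{align*}
\langle H\rangle={}&\|\nabla\psi_0\|_2^2+\frac{\kappa\alpha^3}2(\rho,v\rho)+\frac U2\iint\frac{\gamma_{11}(x,y)^2+\xi_{11}(x,y)^2}{|x-y|}\,dx\,dy\\
&+\Tr(-\Delta\gamma_{11})+\Tr\gamma_{22}-2\sqrt\alpha\,\Tr(\psi_0v^{1/2}\Gamma_{+,21})+U\Tr(\psi_0v\psi_0\Gamma_{+,11}).
\end{align*}

Fix $L$ and $\Lambda$, and let $\alpha\to0$. The kernels of $\gamma$ and $\xi$ are bounded. They vanish unless $|x-y|\le CL$ and $|x|\le C\alpha^{-1/2}$. So the first line equals $\alpha^{-3/2}(\mathsf T[u]+\kappa\mathsf D[u]+o(1))$. In the second line, $\sqrt\alpha\,\psi_0$ may be replaced by $u(\sqrt\alpha z)$ on the support of $\phi_{z,k}$. As $L\to\infty$, the expectations of $-\Delta$, $v^{1/2}$ and $v$ in $\phi_{z,k}$ tend to $k^2$, $\hat v^{1/2}$ and $\hat v$, uniformly for $\Lambda^{-1}\le|k|\le\Lambda$. Thus $\alpha^{3/2}$ times the second line tends to the integral of (\ref{symb}). Letting $\alpha\to0$, $L\to\infty$ and $\Lambda\to\infty$ in this order, its limit is $-\mathsf P[u]-\int u^2$.

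Further, $\langle\hat N\rangle=\alpha^{-5/2}(\int u^2+o(1))$ and $E^{(1)}=-\alpha+O(\alpha^2)$. Hence $\alpha^{3/2}\langle H-E^{(1)}\hat N\rangle$ tends to $(\mathsf T-\mathsf P+\kappa\mathsf D)[u]$.

It remains to fix the particle number. Let $p_j$ be the probability that $\hat N=j$. By Wick's rule the variance of $\hat N$ is $O(\alpha^{-5/2})$. Since $\int u^2<m_0$, Chebyshev's inequality gives $\sum_{j>N}jp_j=o(\alpha^{-5/2})$. For $j\le N$ we have $\mathsf E_j\ge\mathsf E_N$, and $\mathsf E_N\le0$. For $j>N$ we have $\mathsf E_j\ge-C_\kappa\alpha j$, by part (a) and (\ref{cont}). Therefore $\langle H-E^{(1)}\hat N\rangle\ge\mathsf E_N-o(\alpha^{-3/2})$, which completes the proof.
\end{proof}

\section{Applications}\label{sec:5}

\subsection{The stability diagram}

For $N\ge2$ let $U_c^{(N)}(\alpha)$ be the infimum of those $U\ge2\alpha$ for which $E^{(N)}_U=NE^{(1)}$. The energy is monotone in $U$, so there is no binding above this value. The critical repulsion of Ref.~\onlinecite{flst} is $U_c(\alpha)=\sup_NU_c^{(N)}(\alpha)$.

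\begin{theorem}\label{th:diag}
One has
\begin{equation}
\lim_{\alpha\to0}\ \sup_{N\ge2}\ \Bigl|\frac{U_c^{(N)}(\alpha)-2\alpha}{\alpha^3}-\kappa_c(\alpha^{5/2}N)\Bigr|=0 .
\end{equation}
In particular, (\ref{intro}) holds.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:func}, $\kappa_c$ extends continuously to $[0,\infty]$. It suffices to consider sequences with $\alpha\to0$ and $m=\alpha^{5/2}N\to m_0\in[0,\infty]$.

Let $\kappa>\kappa_c(m_0)$. Choose $\lambda>1$ so that eventually $\kappa/\lambda^3>\kappa_c(\lambda^{5/2}m)$. The right side of (\ref{main}) then vanishes, and so $U_c^{(N)}\le2\alpha+\kappa\alpha^3$.

Let $0<\kappa<\kappa_c(m_0)$. Then $\mathcal E_\kappa(m_1)<0$ for some finite $m_1\le m_0$. By Theorem~\ref{th:main}(b) the polarons eventually bind, and so $U_c^{(N)}\ge2\alpha+\kappa\alpha^3$.
\end{proof}

\subsection{The bound phase}

By subadditivity, $\lim_{N\to\infty}\mathsf E_N/N=\inf_N\mathsf E_N/N$.

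\begin{theorem}\label{th:thermo}
Fix $\kappa>0$, and let $U=2\alpha+\kappa\alpha^3$ and $m=\alpha^{5/2}N$. Then
\begin{equation}\label{unifen}
\lim_{\alpha\to0}\ \sup_N\ \Bigl|\frac{\mathsf E_N}{\alpha N}-\frac{\mathcal E_\kappa(m)}m\Bigr|=0 .
\end{equation}
Consequently,
\begin{equation}\label{thermo}
\lim_{N\to\infty}\frac{E^{(N)}_U}N=-\alpha\Bigl(1-\inf_{m>0}\frac{\mathcal E_\kappa(m)}m\Bigr)+o(\alpha).
\end{equation}
The infimum is finite, and it is negative exactly when $\kappa<\kappa_*$.
\end{theorem}

\begin{proof}
By (\ref{main}) and (\ref{cont}), $\mathsf E_N/\alpha N\ge\mathcal E_\kappa(m)/m-C_\kappa(\lambda-1)$ for all $N$, once $\alpha$ is small. For the opposite bound, take a sequence with $m\to m_0$. If $m_0=0$, then $\mathcal E_\kappa(m)=0$ eventually, and we use $\mathsf E_N\le0$. If $0<m_0<\infty$, we use Theorem~\ref{th:main}(b) and the continuity of $\mathcal E_\kappa$, which follows from (\ref{cont}). If $m_0=\infty$, we split the particles into groups of size $\lceil m_1\alpha^{-5/2}\rceil$. Subadditivity and Theorem~\ref{th:main}(b) give $\limsup\mathsf E_N/\alpha N\le\mathcal E_\kappa(m_1)/m_1$ for every $m_1$. This proves (\ref{unifen}). Taking the infimum over $N$ gives (\ref{thermo}).
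\end{proof}

\begin{remark}
Let $0<\kappa<\kappa_*$ and let $\alpha$ be small. By (\ref{main}) and Lemma~\ref{lem:func}, no cluster with $N\le c\,\alpha^{-5/2}$ is bound. So the bound phase is not a gas of bipolarons, or of clusters of any fixed size. On the other hand, clusters of $O(\alpha^{-5/2})$ polarons already give the coefficient of $\alpha$ in (\ref{thermo}) to any prescribed accuracy. These statements concern energies; we prove nothing about the shape of the ground states. Theorem~\ref{th:main}(a) holds for any statistics, so fermions do not bind for $\kappa>\kappa_*$ either. The trial states in part (b) are bosonic, and the exact threshold for fermions is not determined here.
\end{remark}

\appendix

\section{Estimates for a Single Polaron}\label{sec:6}

\begin{lemma}\label{lem:one}
Let $\alpha$ be below a small absolute constant, and let $H_\varepsilon=H^{(1)}_\varepsilon$.

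(a) One has $H_\varepsilon\ge\frac12(-\Delta+H_f)-C\alpha$. For every $N$, $E^{(N)}_{U,\varepsilon}\to E^{(N)}_U$ as $\varepsilon\to0$.

(b) Let $V(x)$ be a bounded function plus a finite sum of repulsive Coulomb potentials. If $-\frac12\Delta+V\ge0$, then $H_\varepsilon+V\ge E^{(1)}_\varepsilon$.

(c) Let $Z_1$ be the Wiener expectation of $e^{A}$. Then $\ln Z_1\le-TE^{(1)}_\varepsilon$, and there is an adapted process $\bar b$ with $|\bar b|\le4\alpha$ such that
\begin{equation}\label{clark}
A-\ln Z_1=\frac12\int_0^T\bar b\cdot dx-\frac14\int_0^T|\bar b|^2dt .
\end{equation}
\end{lemma}

\begin{proof}
(a) This is the argument of Lieb and Yamazaki.\cite{ly} Split the field at $|k|=\Lambda$, and write the high part as a commutator with $\nabla$. For a state $\Theta$ this gives
\[
|(\Theta,\varphi_\varepsilon\Theta)|\le C\Lambda^{1/2}\|\Theta\|\|H_f^{1/2}\Theta\|+C\Lambda^{-1/2}\|\nabla\Theta\|\|(H_f+1)^{1/2}\Theta\| .
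\]
Taking $\Lambda=1$ proves the first claim. Large $\Lambda$ shows that $\varphi$ is infinitesimally form bounded by $-\Delta+H_f$. The same estimate shows that $\varphi-\varphi_\varepsilon$ tends to zero relative to $-\Delta+H_f+1$. This proves the second claim.

(b) Let $P_f$ be the field momentum. Conjugation\cite{llp} by $e^{ixP_f}$ turns $H_\varepsilon$ into the direct integral of
\[
H(P)=(P-P_f)^2+H_f-\sqrt\alpha\,\varphi_\varepsilon(0).
\]
By (a), $H(P)\ge\frac12[(P-P_f)^2+H_f]-C\alpha$. The operator $H(0)$ has zero vacuum expectation and is at least $\frac12-C\alpha$ on $\Omega^\perp$. So its lowest spectral value $E\le0$ is a simple eigenvalue. The normalized eigenvector $\Omega_\alpha$ satisfies $(\Omega_\alpha,(P_f^2+H_f)\Omega_\alpha)\le C\alpha$. By parity, $(\Omega_\alpha,P_f\Omega_\alpha)=0$, and so $E^{(1)}_\varepsilon\le E$.

For $\Upsilon\perp\Omega_\alpha$ we have $|(\Omega,\Upsilon)|^2\le C\alpha\|\Upsilon\|^2$, and hence $(\Upsilon,H_f\Upsilon)\ge(1-C\alpha)\|\Upsilon\|^2$. For $\Theta=y\Omega_\alpha+\Upsilon$ it follows that
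\begin{align*}
(\Theta,(H(P)-E)\Theta)&\ge|y|^2P^2-C\sqrt\alpha\,|y||P|\|\Upsilon\|+\tfrac12\|(P-P_f)\Upsilon\|^2+\tfrac14\|\Upsilon\|^2\\
&\ge\tfrac12|y|^2P^2+\tfrac12\|(P-P_f)\Upsilon\|^2 .
\end{align*}
Return to position space. The conjugation preserves the norm $\|\Theta(x)\|_{\mathcal F}$, whose square is $|y(x)|^2+\|\Upsilon(x)\|^2$. By the diamagnetic inequality,
\[
(\Theta,(H_\varepsilon-E)\Theta)\ge\tfrac12\int\bigl(|\nabla|y||^2+|\nabla\|\Upsilon\||^2\bigr)dx\ge\tfrac12\int\bigl|\nabla\|\Theta(x)\|_{\mathcal F}\bigr|^2dx ,
\]
and (b) follows.

(c) The functional $A$ depends only on the increments of the path. By the Feynman--Kac formula, $Z_1$ is the limit of $(\phi\otimes\Omega,e^{-TH_\varepsilon}\phi\otimes\Omega)$ along dilations of a normalized $\phi\ge0$. This gives the bound on $Z_1$.

The functional $A$ is smooth and bounded, with bounded derivatives. Let $\E_\tau$ denote conditional expectation, given the path up to time $\tau$, in the Wiener measure weighted by $e^A/Z_1$. The Clark--Ocone formula\cite{ocone} gives (\ref{clark}) with
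\begin{equation}\label{bbar}
\bar b(\tau)=2\alpha\int_0^\tau ds\,e^{s-\tau}\,\E_\tau\int_\tau^Te^{\tau-t}\,\nabla v_\varepsilon\bigl(x(t)-x(s)\bigr)\,dt .
\end{equation}
By Girsanov's theorem, $\bar b$ is the drift of the weighted measure. Put
\[
w=(1-\Delta)^{-1}v_\varepsilon=\mathsf p_{2\varepsilon^2}*\frac{1-e^{-|x|}}{|x|}.
\]
Then $0\le w\le1$, $|\nabla w|\le\frac12$, and the Hessian of $w$ has operator norm at most $\frac12v_\varepsilon$.

Suppose that $|\bar b|\le4\alpha\le1$ on $[\tau_1,T]$, and fix $y\in\R^3$. It\^o's formula for $e^{\tau_1-t}w(x(t)-y)$ gives
\[
\E_{\tau_1}\int_{\tau_1}^Te^{\tau_1-t}v_\varepsilon(x(t)-y)\,dt\le\tfrac32 .
\]
It\^o's formula for $e^{\tau_1-t}\nabla w(x(t)-y)$ then gives
\[
\Bigl|\E_{\tau_1}\int_{\tau_1}^Te^{\tau_1-t}\nabla v_\varepsilon(x(t)-y)\,dt\Bigr|\le1+\tfrac12\cdot\tfrac32=\tfrac74 .
\]
By (\ref{bbar}), $|\bar b(\tau)|\le2\alpha(\frac14+\frac74)=4\alpha$ whenever $0\le\tau_1-\tau\le(4\|\nabla v_\varepsilon\|_\infty)^{-1}$. Starting from $\tau_1=T$, finitely many such steps cover $[0,T]$.
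\end{proof}

\begin{thebibliography}{99}
\bibitem{flst} R. L. Frank, E. H. Lieb, R. Seiringer and L. E. Thomas, Publ. Math. IH\'ES \textbf{113}, 39 (2011); arXiv:1004.4892.
\bibitem{gm} M. Griesemer and J. S. M\o ller, Commun. Math. Phys. \textbf{297}, 283 (2010).
\bibitem{ms} T. Miyao and H. Spohn, Ann. Henri Poincar\'e \textbf{8}, 1333 (2007).
\bibitem{lewin} M. Lewin, J. Funct. Anal. \textbf{260}, 3535 (2011).
\bibitem{review} R. L. Frank, E. H. Lieb, R. Seiringer and L. E. Thomas, \emph{Ground state properties of multi--polaron systems}, arXiv:1209.3717.
\bibitem{gridnev} D. K. Gridnev, \emph{Bound states at threshold resulting from Coulomb repulsion}, arXiv:1112.1234.
\bibitem{hos} M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof and B. Simon, J. Phys. A \textbf{16}, 1125 (1983).
\bibitem{fls} R. L. Frank, E. H. Lieb and R. Seiringer, Commun. Math. Phys. \textbf{313}, 405 (2012).
\bibitem{fdl} C. Fefferman and R. de la Llave, Rev. Mat. Iberoam. \textbf{2}, 119 (1986).
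\bibitem{bt} G. A. Bley and L. E. Thomas, \emph{Estimates on functional integrals of quantum mechanics and non--relativistic quantum field theory}, arXiv:1512.00356.
\bibitem{gpv} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, Commun. Math. Phys. \textbf{118}, 31 (1988).
\bibitem{dyson} F. J. Dyson, J. Math. Phys. \textbf{8}, 1538 (1967).
\bibitem{ls} E. H. Lieb and J. P. Solovej, Commun. Math. Phys. \textbf{252}, 485 (2004).
\bibitem{solovej} J. P. Solovej, Commun. Math. Phys. \textbf{266}, 797 (2006).
\bibitem{bfl} R. D. Benguria, R. L. Frank and E. H. Lieb, J. Math. Phys. \textbf{56}, 021901 (2015).
\bibitem{petrov} D. S. Petrov, Phys. Rev. Lett. \textbf{115}, 155302 (2015).
\bibitem{llp} T. D. Lee, F. Low and D. Pines, Phys. Rev. \textbf{90}, 297 (1953).
\bibitem{ly} E. H. Lieb and K. Yamazaki, Phys. Rev. \textbf{111}, 728 (1958).
\bibitem{lions} P.-L. Lions, Commun. Math. Phys. \textbf{109}, 33 (1987).
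\bibitem{lhb} J. L\H{o}rinczi, F. Hiroshima and V. Betz, \emph{Feynman--Kac--Type Theorems and Gibbs Measures on Path Space} (de Gruyter, Berlin, 2011).
\bibitem{follmer} H. F\"ollmer, \emph{Time reversal on Wiener space}, Lecture Notes in Math. \textbf{1158}, 119 (1986).
\bibitem{nam} P. T. Nam, \emph{Bogoliubov theory and bosonic atoms}, arXiv:1109.2875.
\bibitem{ocone} D. Ocone, Stochastics \textbf{12}, 161 (1984).
\end{thebibliography}

\end{document}
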